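# Convergence at rate $n^{4/9}$ when maximising likelihood over regression coefficients and a monotone link

Claude

*Autonomous unpublished manuscript*

**Abstract.** In binary choice, current status regression and monotone single index models, the regression coefficients can be estimated without tuning parameters, by optimising likelihood or least squares jointly over the coefficients and the link. Whether this estimator is root-$n$ consistent has been an open question since Cosslett introduced it in 1983, and the available bound on its error is of order $n^{-1/3}$. We show that it is not root-$n$ consistent. For bounded covariates and a smooth link its error is of exact order $n^{-4/9}$. We find the limit distribution, which for a single coefficient is a multiple of Chernoff's, and we show that the likelihood ratio statistic diverges at rate $n^{1/9}$. The cause is an incomplete integration effect. The profile likelihood is an integral of classification errors, and the integral averages out only part of their noise.

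## 1. Introduction

Regression functions are often assumed to increase with a linear combination of the covariates, in a way that is otherwise unspecified. Binary choice models have this form, as do linear models for current status data and monotone single index models. The obvious estimator of the coefficients maximises the likelihood, or minimises the sum of squares, over the coefficients and the link together. Cosslett (1983) introduced it and proved its consistency. Murphy, van der Vaart and Wellner (1999) bounded its error by $O_P(n^{-1/3})$, and Balabdaoui, Durot and Jankowski (2019) obtained that order for least squares.

Other estimators are known to be root-$n$ consistent. They smooth or penalise the link, or solve an estimating equation; see Klein and Spady (1993), Murphy, van der Vaart and Wellner (1999), Groeneboom and Hendrickx (2018) and Balabdaoui, Groeneboom and Hendrickx (2019). For the original estimator, Groeneboom and Hendrickx (2018) record the question as open, together with a conjecture of Li and Zhang (1998) that it is root-$n$ consistent but inefficient. The least squares version is discussed by Balabdaoui and Groeneboom (2021), and Tanaka (2008) conjectured a rate near $n^{0.45}$ for it. We know of no earlier proof of a rate faster than $n^{1/3}$, or of a lower bound that excludes $n^{1/2}$.

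We show that the rate is exactly $n^{4/9}$, for both criteria and any fixed number of covariates, and we derive the limit distribution. We also show that Wilks' theorem fails: confidence regions based on the profile likelihood and a chi-squared quantile have coverage tending to zero.

The underlying mechanism resembles the "integration effect" described by Carroll, Delaigle and Hall (2013) in their study of classifiers for functional data. They found that the local stochastic error of a smoother shrinks to parametric size when it enters a statistic linearly through an integral. Terms that are nonlinear in that error can survive the integration and decide the outcome. We write the profile likelihood as an integral of minimised classification errors and calculate how much noise the integral removes. With fixed classification thresholds it would remove enough to give parametric behaviour. The thresholds are chosen from the data, however, and they take only about $n^{1/3}$ values. The noise that remains dominates the score.

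## 2. Model and methodology

### 2.1. Model

We observe independent copies $(X_i,Y_i)$, $1\le i\le n$, of $(X,Y)$, where $X=(T,Z)\in\mathbb R\times\mathbb R^p$ and
$$E(Y\mid X)=F(U),\qquad U=T+\beta_0^{\top}Z. \tag{2.1}$$
The vector $\beta_0$ and the nondecreasing function $F$ are unknown. The coefficient of $T$ is set to 1 to fix the scale.

When $Y\in\{0,1\}$, (2.1) is the binary choice model. It is also the current status regression model. There an event occurs at time $\varepsilon-\beta_0^\top Z$, where $\varepsilon$ is independent of $X$ and has distribution function $F$, and $Y$ records whether it has occurred by the inspection time $T$. For general $Y$, (2.1) is the monotone single index model.

### 2.2. Estimating $\beta_0$

Given a positive weight function $w$, define the profile criterion
$$\ell_n(\beta)=\max_{\psi}\sum_{i=1}^n\mathcal Q\{Y_i,\psi(T_i+\beta^\top Z_i)\},\qquad \mathcal Q(y,x)=\int_y^x(y-c)\,w(c)\,dc. \tag{2.2}$$
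The maximum is over nondecreasing $\psi$, with values in $[0,1]$ if the responses lie there. For binary $Y$ and $w(c)=1/\{c(1-c)\}$, $\ell_n$ is the profile log-likelihood. For $w\equiv1$ it is minus half the residual sum of squares.

Let $\hat\beta$ be any measurable maximiser of $\ell_n$ over a compact set $\mathcal B$. The maximum is attained because $\ell_n$ takes finitely many values.

### 2.3. Expressing the criterion through classifiers

We have $\mathcal Q(y,x)=\int w(c)(y-c)\{I(x>c)-I(y>c)\}\,dc$, and each set $\{\psi>c\}$ is a half-line. This gives the inequality "$\le$" in
$$\ell_n(\beta)=\int w(c)\Big\{\max_t\sum_{i=1}^n(Y_i-c)\,I(T_i+\beta^\top Z_i>t)-\sum_{i=1}^n(Y_i-c)_+\Big\}\,dc. \tag{2.3}$$
Equality is attained by the isotonic regression. That function is the slope of the greatest convex minorant of the cumulative sums of the responses, so for every $c$ it crosses level $c$ at a minimiser of the cumulative sums of $Y_i-c$.

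For binary data, the term in braces is minus the least training error of a threshold classifier, when the two kinds of error cost $c$ and $1-c$. Representations of this type go back at least to Schervish (1989). At a single level $c$ we have the maximum score criterion of Manski (1975), whose cube-root behaviour was established by Kim and Pollard (1990).

Our analysis of (2.3) borrows three further devices. Cutting an integral over levels into nearly independent blocks is used for monotone estimators by Groeneboom, Hooghiemstra and Lopuhaä (1999). Comparing maxima through a smooth approximation follows Chatterjee (2005) and Chernozhukov, Chetverikov and Kato (2013). Magnifying a Brownian path at its maximum follows Asmussen, Glynn and Pitman (1995).

## 3. Theoretical properties

### 3.1. Maximum likelihood and other criteria for bounded responses

We begin with notation. Let $g$ be the density of $U$, let $\sigma^2(u)=\operatorname{var}(Y\mid U=u)$, and let $Q_u$ be $g(u)$ times the conditional law of $Z$ given $U=u$.

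Let $W$ be a two-sided standard Brownian motion, and let $\tau_s$ maximise $W(t)-(t-s)^2$. The law of $\tau_0$ is Chernoff's distribution. For a compactly supported law $\nu$ on $\mathbb R$, let $R$ be a continuous, centred, stationary Gaussian process with
$$\operatorname{cov}\{R(0),R(t)\}=\iint(\zeta-\zeta'-|t|)_+\,\nu(d\zeta)\,\nu(d\zeta').$$
Let $B$ be an independent two-sided three-dimensional Bessel process started at 0. Put
$$\kappa=\int P(\tau_s=\tau_0)\,ds,\qquad \xi_\nu=\sup_t\Big\{R(t)-\int B(t-\zeta)\,\nu(d\zeta)\Big\},\qquad \omega(\nu)=E(\xi_\nu^2). \tag{3.1}$$
Translating $\nu$ leaves $\omega(\nu)$ unchanged, and dilating $\nu$ by a positive factor multiplies $\omega(\nu)$ by that factor.

Writing $\nu_{u,\vartheta}$ for the law of $\vartheta^\top Z$ given $U=u$, define
$$A=\int w\{F(u)\}\,F'(u)^2\operatorname{cov}(Z\mid U=u)\,g(u)\,du, \tag{3.2}$$
$$\Gamma(\vartheta)=4^{1/3}\kappa\int w\{F(u)\}^2\,\sigma(u)^{8/3}F'(u)^{4/3}g(u)^{2/3}\,\omega(\nu_{u,\vartheta})\,du. \tag{3.3}$$
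For maximum likelihood, $A$ is the efficient information matrix.

Our assumptions are as follows.

**(3.4)** (a) $Z$ is bounded, $\beta_0$ is interior to $\mathcal B$, and $T+\beta^\top Z$ has a density that is bounded uniformly in $\beta\in\mathcal B$. (b) The density $g$ is supported on $[a,b]$, and for some $r_0,r_1\ge0$ the ratio $g(u)/\{(u-a)^{r_0}(b-u)^{r_1}\}$ is bounded away from zero and infinity on $(a,b)$. (c) There is a finite set $\mathcal E$, containing $a$ and $b$, such that $\|Q_u-Q_{u'}\|_{\rm TV}\le C|u-u'|^{1/2}$ whenever $[u,u']$ does not meet $\mathcal E$. (d) $E\{\operatorname{cov}(Z\mid U)\}$ is nonsingular.

**(3.5)** On $[a,b]$, the derivative $F'$ exists and is Lipschitz, $F'>0$ and $\sigma^2>0$.

**(3.6)** (a) $Y=\Upsilon(U,\varepsilon)$, where $\Upsilon$ takes values in $[0,1]$, $\varepsilon$ is independent of $X$, and $E|\Upsilon(u,\varepsilon)-\Upsilon(u',\varepsilon)|\le C|u-u'|$. (b) The function $w$ is continuous and positive on $(0,1)$, and $c(1-c)w(c)$ is bounded.

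The design conditions in (3.4) hold, for example, when $X$ has a positive Lipschitz density on a closed box or ellipsoid. They also permit discrete components of $Z$. For binary responses, (3.6)(a) follows from (3.5) on taking $\Upsilon(u,\varepsilon)=I\{\varepsilon\le F(u)\}$ with $\varepsilon$ uniform. Logit and probit links satisfy (3.5).

The following theorem is proved in the Appendix.

**Theorem 1.** *Assume (3.4)–(3.6). Then $0<\Gamma(\vartheta)<\infty$ for $\vartheta\ne0$, and there is a continuous centred Gaussian process $\mathbb G$ on $\mathbb R^p$ with $\mathbb G(0)=0$ and $\operatorname{var}\{\mathbb G(\vartheta)-\mathbb G(\vartheta')\}=\Gamma(\vartheta-\vartheta')$. With probability 1, the process*
$$\mathbb M(\vartheta)=\mathbb G(\vartheta)-\tfrac12\vartheta^\top A\vartheta$$
*has a unique maximiser $\Theta$, and $\Theta\neq0$ and $\mathbb M(\Theta)>0$. Moreover*
$$n^{4/9}(\hat\beta-\beta_0)\xrightarrow{d}\Theta,\qquad n^{-1/9}\{\ell_n(\hat\beta)-\ell_n(\beta_0)\}\xrightarrow{d}\mathbb M(\Theta). \tag{3.7}$$
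*If $p=1$, then $\Theta$ has the law of $\{4\Gamma(1)/A^2\}^{1/3}\tau_0$.*

In particular, both $n^{1/2}|\hat\beta-\beta_0|$ and the likelihood ratio statistic tend to infinity in probability. This happens at every fixed distribution that satisfies the assumptions.

#### 3.1.1. Why the integration effect is incomplete

The argument in this subsection is heuristic and is not used in the proof. Move $\beta$ a distance $\delta\ll n^{-1/3}$ from $\beta_0$. At each level $c$ about $n\delta$ observations cross the threshold, so the integrand in (2.3) changes by a quantity with variance of order $n\delta$.

Suppose first that the thresholds were fixed at $F^{-1}(c)$. Levels more than a multiple of $\delta$ apart would then involve different observations, and integration would reduce the variance to order $n\delta^2$. This is the full integration effect. Balancing $(n\delta^2)^{1/2}$ against the mean loss, of order $n\delta^2$, would give $\delta\asymp n^{-1/2}$.

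The actual thresholds are the jump points of the isotonic regression. Each serves a range of levels of width about $n^{-1/3}$, and within such a range there is no averaging. The variance therefore falls only to order $n^{2/3}\delta$. Balancing $(n^{2/3}\delta)^{1/2}$ against $n\delta^2$ gives $\delta\asymp n^{-4/9}$.

In (3.3), $\kappa$ measures the range of levels served by one threshold. The factor $\omega$ measures the noise at that threshold after it has been re-optimised.

#### 3.1.2. Other remarks

**Remark 1 (Normalisation).** Some authors give the coefficient vector unit length. The criterion depends only on the direction of $(1,\beta^\top)$, so the delta method transfers (3.7) to that normalisation, for maximisation over the same set of directions.

**Remark 2 (Scope).** The assumptions exclude unbounded covariates, and in the binary case they exclude links that reach 0 or 1 on the support of $U$. We make no claim about those cases.

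**Remark 3 (Separation of the rates).** The ratio of $n^{-4/9}$ to $n^{-1/2}$ is $n^{1/18}$, which rises only from 1.47 at $n=10^3$ to 1.90 at $n=10^5$. The two rates are therefore hard to tell apart by simulation.

### 3.2. Least squares with unbounded errors

Theorem 1 covers least squares for bounded responses. The next result includes the usual model with normal errors.

**Theorem 2.** *Assume (3.4) and (3.5). Let $w\equiv1$ and $Y=F(U)+\varepsilon$, where $\varepsilon$ is independent of $X$, has mean zero, and satisfies $E(e^{t|\varepsilon|})<\infty$ for some $t>0$. Then all the conclusions of Theorem 1 hold.*

## 4. Analytical illustration

Consider two-sample current status data. Let $Z$ be a nondegenerate binary variable, let $T$ be independent of $Z$ and uniform on $[a,b]\subset(0,1)$, and take $\beta_0=0$ and $F(u)=u$. By Theorem 1, the limit law of $n^{4/9}\hat\beta$ depends on $w$ only through the scale factor
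$$\left[\int_a^b w(u)^2\{u(1-u)\}^{4/3}\,du\Big/\Big\{\int_a^b w(u)\,du\Big\}^2\right]^{1/3}.$$
By the Cauchy–Schwarz inequality this is smallest exactly when $w(u)$ is proportional to $\{u(1-u)\}^{-4/3}$ on $[a,b]$. The likelihood uses the exponent $-1$. So maximum likelihood is not optimal even within the family (2.2).

## Appendix: Proofs of Theorems 1 and 2

### A.1. Preliminary results

We prove the theorems together. Rescale $Z$ so that $|Z|\le1$. We write "whp" for "with probability $1-O(n^{-K})$ for every $K$". The symbol $\tilde O(x)$ denotes a quantity bounded by $x$ times a fixed power of $\log n$, uniformly in the other variables. All random variables below have moments that grow at most polynomially in $n$, so the exceptional events are negligible in moment calculations. Put
$$L=(\log n)^6,\qquad h=n^{-1/3}L,\qquad \rho_0=n^{-1/3}L^{1/2}.$$

In the setting of Theorem 2, replace $\varepsilon$ by $\varepsilon I(|\varepsilon|\le\log^2n)$ minus its mean. Whp this shifts all responses by the same constant, which leaves $\ell_n$ unchanged. It alters $\sigma^2$ by $O(n^{-K})$ for every $K$. In both settings we may therefore assume that $Y=\Upsilon(U,\varepsilon)$, that $|\Upsilon|\le C\log^2n$, and that
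$$E|\Upsilon(u,\varepsilon)-\Upsilon(u',\varepsilon)|+|\sigma^2(u)-\sigma^2(u')|\le C|u-u'|. \tag{A.1}$$

**Half-spaces.** Write $\theta=\beta-\beta_0$, $\hat\theta=\hat\beta-\beta_0$ and $U_\theta=U+\theta^\top Z$. Let $G_\theta$ be the distribution function of $U_\theta$, and put $G=G_0$. We index half-spaces by their probability:
$$H(v,\theta)=\{U_\theta>G_\theta^{-1}(v)\},\qquad P\{H(v,\theta)\}=1-v.$$
Let $|\theta|,|\theta'|\le\rho$, $u=G^{-1}(v)$ and $\Delta=H(v,\theta)\triangle H(v,\theta')$. Both $|U_\theta-U_{\theta'}|$ and $|G_\theta^{-1}-G_{\theta'}^{-1}|$ are at most $|\theta-\theta'|$. Hence, using (3.4)(a),
$$\Delta\subset\{|U-u|\le2\rho\},\qquad P(\Delta)\le C|\theta-\theta'|. \tag{A.2}$$
Define
$$\gamma_\theta(v)=E[(Y-c)\{I_{H(v,0)}-I_{H(v,\theta)}\}].$$
This does not depend on $c$, because the two half-spaces have equal probability. Taking $c=F(u)$ gives
$$0\le\gamma_\theta(v)\le C|\theta|^2,\qquad |\gamma_\theta(v)-\gamma_{\theta'}(v)|\le C\rho\,P(\Delta). \tag{A.3}$$

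Suppose that $u$ is further than $2|\theta|$ from $\mathcal E$, and put $x=G_\theta^{-1}(v)-u$. Replacing $Q_{u'}$ by $Q_u$ for $|u'-u|\le2|\theta|$, we obtain from (3.4)(c)
$$0=P\{H(v,\theta)\}-P\{H(v,0)\}=\int(\theta^\top z-x)\,Q_u(dz)+O(|\theta|^{3/2}),$$
$$\gamma_\theta(v)=\tfrac12F'(u)\int(\theta^\top z-x)^2\,Q_u(dz)+O(|\theta|^{5/2}).$$
With $\mu(u)=E(Z\mid U=u)$, and since $|x|\le|\theta|$, it follows that
$$G_\theta^{-1}(v)=u+\theta^\top\mu(u)+O\{|\theta|^{3/2}/g(u)\}, \tag{A.4}$$
$$\gamma_\theta(v)=\tfrac12F'(u)g(u)\,\theta^\top\operatorname{cov}(Z\mid U=u)\,\theta+O(|\theta|^{5/2}). \tag{A.5}$$

**A uniform deviation bound.** Extend the sample to an infinite sequence, and let $N$ be an independent Poisson variable with mean $n$. Whp $|N-n|\le(nL)^{1/2}$. Let $\mathcal I$ be $\{1,\dots,n\}$, or $\{1,\dots,N\}$, or their symmetric difference. Then whp, simultaneously for all half-spaces $H,H'$ and all $|c|\le C\log^2n$, the function $f=(y-c)(I_H-I_{H'})$ satisfies
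$$\Big|\sum_{i\in\mathcal I}\{f(X_i,Y_i)-Ef\}\Big|\le C\big[\{|\mathcal I|\,P(H\triangle H')\,L\}^{1/2}+L\big]. \tag{A.6}$$
To see this, use the relative deviation inequality [Boucheron, Bousquet and Lugosi (2005), Theorem 5.1]. It implies that for $k\le2n$ observations, whp, the count in every set $D$ of a fixed VC class is within $C[\{kP(D)\}^{1/2}\log n+\log^2n]$ of its mean. Apply it, given $N$, to the sets $\{x\in H\setminus H',\,y>t\}$, and integrate over $t$.

**Two lemmas.** These are proved in Section A.7. For $\Phi:\mathbb R^J\to\mathbb R$, let $|\Phi|_k$ be the supremum of the sum of the absolute values of its $J^k$ partial derivatives of order $k$. Let $\|\cdot\|$ denote the largest absolute entry of a vector or matrix.

**Lemma 1.** *For $k=0,1$, let $\mathbf S_k\in\mathbb R^J$ be the sum of a Gaussian vector, possibly constant, and an independent sum $\sum_x\phi_k(x)$ over a Poisson process with finite intensity $\Lambda$. Suppose that $\|\phi_k\|\le M_0$. Then, for smooth $\Phi$,*
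$$|E\Phi(\mathbf S_1)-E\Phi(\mathbf S_0)|\le|\Phi|_1\|E\mathbf S_1-E\mathbf S_0\|+|\Phi|_2\|\operatorname{cov}\mathbf S_1-\operatorname{cov}\mathbf S_0\|+M_0^2|\Phi|_3\int\|\phi_1-\phi_0\|\,d\Lambda.$$

We shall apply it to the smooth maximum $\Phi_\eta(x)=\eta\log\sum_je^{x_j/\eta}$. This differs from $\max_jx_j$ by at most $\eta\log J$, and $|\Phi_\eta|_k\le6\eta^{1-k}$ for $k=1,2,3$.

Next let $\nu$ be a law on $[-2,2]$ with mean zero, and let $\mathbb W$ be Gaussian white noise with intensity $dx\,\nu(d\zeta)$. For $0\le\alpha\le1$ define
$$W_\alpha(t)=\int\{I(x+\alpha\zeta>t)-I(x>0)\}\,d\mathbb W,$$
$$d_\alpha(s)=\sup_t\{W_\alpha(t)-(t-s)^2\}-\sup_t\{W_0(t)-(t-s)^2\}.$$
For $\alpha>0$ put $\mathcal R_\alpha(s)=\alpha^{-1}\operatorname{cov}\{d_\alpha(0),d_\alpha(s)\}$.

**Lemma 2.** *For an absolute constant $C$, $|\mathcal R_\alpha(s)|\le Ce^{-|s|}$. As $\alpha\to0$, $\mathcal R_\alpha(s)\to\omega(\nu)P(\tau_s=\tau_0)$ for each $s$. Also $0<\kappa<\infty$, and $\omega(\nu)>0$ unless $\nu$ is a point mass.*

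By Lemma 2 and (3.4)(d), $0<\Gamma(\vartheta)\le C|\vartheta|$ for $\vartheta\ne0$. Condition (3.4)(d) also makes $A$ positive definite.

### A.2. Initial calculation of $\ell_n$

Throughout this section we work on the event where (A.6) holds and $|N-n|\le(nL)^{1/2}$. Let $\mathcal C=(F(a),F(b))$.

For $c<F(a)$, the maximum in (2.3) equals $\sum_i(Y_i-c)$, which is free of $\beta$, plus
$$\max_t\sum_i(c-Y_i)\,I(U_{\theta i}\le t).$$
This quantity is nonnegative, and by (A.6) it is at most $CL[1+\{F(a)-c\}^{-1}]$. It is also $\tilde O(n)$, it vanishes for $c<-C\log^2n$, and in the setting of Theorem 1 it is at most $cn$. Its integral against $w$ is therefore $\tilde O(1)$. The same argument applies for $c>F(b)$. So levels outside $\mathcal C$ contribute $\tilde O(1)$ to $\ell_n(\beta)-\ell_n(\beta_0)$.

For $c\in\mathcal C$ put $u_c=F^{-1}(c)$, $v_c=G(u_c)$ and $H_c=H(v_c,0)$. For a half-space $H$ let $f_{c,H}=(y-c)(I_H-I_{H_c})$ and
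$$e=-Ef_{c,H}=E\{|F(U)-c|\,I_{H\triangle H_c}\}.$$
Since $F(U)$ has a bounded density, $P(H\triangle H_c)\le Ce^{1/2}$. By (A.6) and Young's inequality, for $k=n$ and $k=N$,
$$\Big|\sum_{i\le k}f_{c,H}(X_i,Y_i)+ne\Big|\le\tfrac12ne+Cn^{1/3}L^{2/3}. \tag{A.7}$$

Let $\pi_c(\theta)=P\{H(v_c,\theta)\triangle H_c\}$. For $H=\{U_\theta>t\}$ we have
$$P\{H\triangle H(v_c,\theta)\}=|P(H)-P(H_c)|\le P(H\triangle H_c),$$
and so $P(H\triangle H_c)\ge\pi_c(\theta)/2$.

We claim that $\int_{\mathcal C}\pi_c(\theta)\,dc\ge|\theta|/C$ on $\mathcal B-\beta_0$. For small $\theta$ this follows from (A.5) and the bound $\gamma_\theta(v_c)\le C|\theta|\pi_c(\theta)$. By (A.2) the integral is continuous in $\theta$. If it vanishes, then $G_\theta(U_\theta)=G(U)$ almost surely, so $\theta^\top Z$ is a function of $U$, and $\theta=0$ by (3.4)(d). Compactness proves the claim.

Now (2.3), (A.7) and the Cauchy–Schwarz inequality give
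$$\ell_n(\beta_0+\theta)-\ell_n(\beta_0)\le-n|\theta|^2/C+Cn^{1/3}L^{2/3}.$$
Hence $|\hat\theta|\le\rho_0$ whp. From now on $|\theta|\le\rho_0$.

Define
$$S_c(v,\theta)=\sum_{i\le N}(Y_i-c)\,I_{H(v,\theta)}(X_i),\qquad m_c(\theta)=\max_{v\in\mathcal V_c}S_c(v,\theta),$$
where $\mathcal V_c$ consists of the multiples of $1/n$ in $(0,1)$ that lie within $h$ of $v_c$. For $\mathcal S\subset\mathcal C$ put
$$M_{\mathcal S}(\theta)=\int_{\mathcal S}w(c)\{m_c(\theta)-m_c(0)\}\,dc.$$

Consider a half-space $H=\{U_\theta>t\}$ that maximises the sum in (A.7), for either $k=n$ or $k=N$. Comparing it with $H(v_c,\theta)$ and using (A.3) shows that $e\le C\rho_0^2$. Thus $P(H\triangle H_c)\le C\rho_0\le h/2$. On half-spaces with $e\le C\rho_0^2$, (A.6) shows that the sums for $k=n$ and $k=N$ differ by $\tilde O(n^{1/12})$. Replacing the maximiser by the nearest $H(v,\theta)$ with $v\in\mathcal V_c$ changes the sum by $\tilde O(1)$, again by (A.6). Therefore whp, uniformly in $|\theta|\le\rho_0$,
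$$\ell_n(\beta_0+\theta)-\ell_n(\beta_0)=M_{\mathcal C}(\theta)+\tilde O(n^{1/12}). \tag{A.8}$$

### A.3. Approximation to the mean of $M_{\mathcal C}$

Fix $\theta\ne0$ and $c\in\mathcal C$. Put $U^*=G^{-1}\{G_\theta(U_\theta)\}$ and $Y^*=\Upsilon(U^*,\varepsilon)$. Then $(U^*,Y^*)$ has the law of $(U,Y)$. Almost surely $|U^*-U|\le2|\theta|$ and $H(v,\theta)=\{U^*>G^{-1}(v)\}$. So the process
$$S_c^*(v)=\sum_{i\le N}(Y_i^*-c)\,I_{H(v,\theta)}(X_i)$$
has the law of $S_c(\cdot,0)$. We apply Lemma 1 to the two vectors with entries
$$S_c(v,\theta)-S_c(v_c,\theta)+n\{\gamma_\theta(v)-\gamma_\theta(v_c)\}\quad\text{and}\quad S_c^*(v)-S_c^*(v_c),\qquad v\in\mathcal V_c.$$

Their means agree. To compare their covariances, let $\chi(u)=\sigma^2(u)+\{F(u)-c\}^2$, which is Lipschitz by (A.1). Since the half-spaces $H(v,\theta)$ are nested, each nonzero entry of the difference of covariance matrices is a difference of two terms of the form
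$$nE[\chi(U)\{I_{H(v,\theta)}-I_{H(v,0)}\}].$$
We may subtract the constant $\chi\{G^{-1}(v)\}$ from $\chi(U)$ here, so by (A.2) each term is $O(n|\theta|^2)$. Finally, by (A.1), the integral in Lemma 1 is at most
$$nE[\,|Y-Y^*|\,I\{|G_\theta(U_\theta)-v_c|\le h\}]\le Cnh|\theta|.$$

Take $\Phi=\Phi_\eta$ with $\eta=n^{1/2}|\theta|+(nh|\theta|)^{1/3}$. Since $ES_c(v_c,\theta)+n\gamma_\theta(v_c)=ES_c^*(v_c)$, Lemma 1 yields
$$E\max_{v\in\mathcal V_c}\{S_c(v,\theta)+n\gamma_\theta(v)\}=Em_c(0)+\tilde O(\eta).$$
Up to $\tilde O(\eta)$, therefore, $Em_c(0)-Em_c(\theta)$ lies between the least and greatest values of $n\gamma_\theta$ on $\mathcal V_c$.

For each $c$ with $u_c\notin\mathcal E$, (A.5) shows that both of these values equal
$$\tfrac12nF'(u_c)g(u_c)\,\theta^\top\operatorname{cov}(Z\mid U=u_c)\,\theta+o(n|\theta|^2),$$
uniformly in $|\theta|\le\rho_0$. By (A.3) we may use dominated convergence in $c$. Thus, uniformly in $|\theta|\le\rho_0$,
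$$EM_{\mathcal C}(\theta)=-\tfrac12n\,\theta^\top A\theta+o(n|\theta|^2)+\tilde O\big(n^{1/2}|\theta|+n^{2/9}|\theta|^{1/3}\big). \tag{A.9}$$

### A.4. Bounds for the fluctuations, up to logarithmic factors

Let $\bar M_{\mathcal S}=M_{\mathcal S}-EM_{\mathcal S}$. Divide the levels into blocks $\mathcal C_j=\{c\in\mathcal C:5jh\le v_c<5(j+1)h\}$. By (A.2), $m_c(\theta)-m_c(\theta')$ depends only on Poisson points with $|G(U_i)-v_c|\le2h$. The contributions of the blocks therefore form a 1-dependent sequence, and those with $j$ of the same parity are independent.

By (A.2), (A.3) and (A.6), whp, simultaneously in $c$, $\theta$ and $\theta'$,
$$|m_c(\theta)-m_c(\theta')|\le\max_{v\in\mathcal V_c}|S_c(v,\theta)-S_c(v,\theta')|=\tilde O\Big[1+\max_{v\in\mathcal V_c}\{nP(\Delta)\}^{1/2}\Big]. \tag{A.10}$$
Here the mean term $Cn\rho_0P(\Delta)$ has been absorbed by using $n\rho_0^2P(\Delta)=\tilde O(1)$.

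Let $\bar g_j$ be the supremum of $g(u)$ over $5(j-1)h\le G(u)\le5(j+2)h$. If $\theta'=0$ and $c\in\mathcal C_j$, then $P(\Delta)\le4|\theta|\bar g_j$. By (3.4)(b),
$$g\{G^{-1}(v)\}\asymp v^{r_0/(1+r_0)}(1-v)^{r_1/(1+r_1)}.$$
Both exponents are less than 1. Since $dc=F'\,dv/g$, it follows that $|\mathcal C_j|\bar g_j\le Ch$ for every $j$, including the end blocks. Here $|\mathcal S|$ denotes Lebesgue measure.

Thus (A.10) bounds the contribution of each block to $M_{\mathcal S}(\theta)$, and the squares of the bounds sum to $\tilde O(1+nh|\mathcal S||\theta|)$. Clip each contribution at its bound and apply Hoeffding's inequality to each parity. Take a union bound over a lattice of mesh $1/n$ in $\theta$, and use (A.10) between lattice points. We conclude that there is a $K_0$ such that, for each nonrandom $\mathcal S$, whp and for all $|\theta|\le\rho_0$,
$$|\bar M_{\mathcal S}(\theta)|\le L^{K_0}\{1+n^{1/3}(|\mathcal S||\theta|)^{1/2}\}. \tag{A.11}$$

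Combining (A.8), (A.9) and (A.11) with $\ell_n(\hat\beta)\ge\ell_n(\beta_0)$ gives $n|\hat\theta|^2=\tilde O(n^{1/3}|\hat\theta|^{1/2}+n^{1/9})$. Hence, for some $K_1$, whp
$$|\hat\theta|\le n^{-4/9}L^{K_1}. \tag{A.12}$$

Fix $K_2>2K_0+K_1$, and let $\mathcal C^\circ$ be the set of $c\in\mathcal C$ for which $u_c$ is at least $L^{-K_2}$ from $\mathcal E$. Put
$$\mathbb G_n(\vartheta)=n^{-1/9}\bar M_{\mathcal C^\circ}(n^{-4/9}\vartheta).$$
Apply (A.11) to $\mathcal C\setminus\mathcal C^\circ$, and note that the last term in (A.9) is $\tilde O(n^{2/27})$ in the range (A.12). Whp, uniformly in $|\vartheta|\le L^{K_1}$,
$$n^{-1/9}\{\ell_n(\beta_0+n^{-4/9}\vartheta)-\ell_n(\beta_0)\}=\mathbb G_n(\vartheta)-\tfrac12\vartheta^\top A\vartheta+o(1+|\vartheta|^2). \tag{A.13}$$

On $\mathcal C^\circ$ we have $1/g(u_c)=\tilde O(1)$, so $|\mathcal C^\circ\cap\mathcal C_j|=\tilde O(n^{-1/3})$. By (A.2) and (A.10), the contribution of each block to $\mathbb G_n(\vartheta)-\mathbb G_n(\vartheta')$ is whp
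$$\tilde O\{n^{-1/6}(n^{-1/9}+|\vartheta-\vartheta'|^{1/2})\}. \tag{A.14}$$
There are $O(n^{1/3})$ blocks. The argument for (A.11) now gives a $K_3$ such that whp, for all $|\vartheta|,|\vartheta'|\le L^{K_1}$,
$$|\mathbb G_n(\vartheta)-\mathbb G_n(\vartheta')|\le L^{K_3}(n^{-1/9}+|\vartheta-\vartheta'|^{1/2}). \tag{A.15}$$

### A.5. Approximation to the variance of $\mathbb G_n$

Let $\theta=n^{-4/9}\vartheta$, $\theta'=n^{-4/9}\vartheta'$ and $\delta=|\theta-\theta'|$, where
$$|\vartheta|,|\vartheta'|\le L^{K_1},\qquad|\vartheta-\vartheta'|\ge L^{-2K_3-1}. \tag{A.16}$$
Put $D_c=m_c(\theta)-m_c(\theta')$. Take $c,c'\in\mathcal C^\circ$ with $|v_c-v_{c'}|\le5h$. For other pairs of levels, $D_c$ and $D_{c'}$ are independent.

Write $u=u_c$, and let $g$, $\sigma$, $\mu$ and $F'$ denote values at $u$. Define
$$q=F'/g,\qquad\lambda=\Big(\frac{4\sigma^2}{nq^2}\Big)^{1/3},\qquad\alpha=\frac{g\delta}{\lambda},\qquad s=\frac{c'-c}{q\lambda}.$$
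Then $\frac12nq\lambda^2=\sigma(n\lambda)^{1/2}$, $\alpha=\tilde O(n^{-1/9})$ and $h/\lambda\ge L/C$. Let $\nu$ be the law of $\zeta=(\theta-\theta')^\top(Z-\mu)/\delta$ given $U=u$.

We compare two vectors. The first has entries
$$S_{c''}(v,\theta'')-S_{c''}(v_c,\theta'),\qquad c''\in\{c,c'\},\quad\theta''\in\{\theta',\theta\},\quad v\in\mathcal V_{c''}. \tag{A.17}$$
The second has the corresponding entries
$$\sigma(n\lambda)^{1/2}\{W_{\alpha''}(t)-t^2+2s''t\},\qquad t=(v-v_c)/\lambda. \tag{A.18}$$
Here $s''$ is $0$ or $s$ according as $c''$ is $c$ or $c'$, and $\alpha''$ is $0$ or $\alpha$ according as $\theta''$ is $\theta'$ or $\theta$. Only points with $|U_i-u|=\tilde O(n^{-1/3})$ contribute to (A.17), and this range does not meet $\mathcal E$. In particular the integral in Lemma 1 is $\tilde O(n^{2/3})$.

*Means.* By (A.3), the mean of (A.17) is
$$-n\int_{v_c}^v[F\{G^{-1}(x)\}-c'']\,dx+\tilde O(n^{1/9}).$$
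The derivative of $F\circ G^{-1}$ is $q+\tilde O(n^{-1/6})$ on the range of integration. So the means of (A.17) and (A.18) differ by $\tilde O(n^{1/6})$.

*Covariances.* Each covariance in (A.17) has the form $nE\{(Y-c_1)(Y-c_2)\iota_1\iota_2\}$, where $\iota_1$ and $\iota_2$ are functions of the type $I_{H(v,\theta'')}-I_{H(v_c,\theta')}$. We make three replacements:

1. Replace $E\{(Y-c_1)(Y-c_2)\mid X\}$ by $\sigma^2$, from which it differs by $\tilde O(n^{-1/3})$.
2. Replace $Q_{u'}$ by $Q_u$, from which it differs by $\tilde O(n^{-1/6})$.
3. Replace each threshold $G_{\theta''}^{-1}(v)$ by $u+(v-v_c)/g+\theta''^\top\mu$, from which it differs by $\tilde O(n^{-1/2})$, by (A.4) and (3.4)(c).

Each changes the covariance by $\tilde O(n^{1/2})$. Now substitute $x=g\{u'-u+\theta'^\top(z-\mu)\}/\lambda$. The measure $du'\,Q_u(dz)$ becomes $\lambda\,dx\,\nu(d\zeta)$, and the modified half-spaces become $\{x+\alpha''\zeta>t\}$. The result is exactly the covariance of (A.18).

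*Maxima.* The variables $D_c$ and $D_{c'}$ are differences of maxima of entries of (A.17). By (A.10) they are $\tilde O(n^{5/18})$ whp. So are their counterparts for (A.18), because $\operatorname{var}\{W_\alpha(t)-W_0(t)\}\le2\alpha$. Let $\varpi=n^{5/18}L^K$ be such a bound. Let $\varphi$ be a smooth, compactly supported function equal to the identity on $[-2,2]$.

In $\varphi(D_c/\varpi)$, $\varphi(D_{c'}/\varpi)$ and their product, replace each maximum by $\Phi_\eta$ with $\eta=n^{1/4}$. This changes the three functions by $\tilde O(n^{-1/36})$. The resulting functions satisfy $|\Phi|_k\le C\varpi^{-1}\eta^{1-k}$, so the bound in Lemma 1 is
$$\tilde O\{n^{-5/18}(n^{1/6}+n^{1/2-1/4}+n^{2/3-1/2})\}=\tilde O(n^{-1/36}).$$

In (A.18), $t$ runs over a grid of spacing $1/(n\lambda)$ in an interval of half-width $h/\lambda\ge L/C$, centred at $s''+o(1)$. Recall the standard tail bound [see Groeneboom (1989)]
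$$P(|\tau_s-s|>x)\le C\exp(-x^3/C). \tag{A.19}$$
Together with the Brownian modulus of continuity, it shows that passing from the grid to all real $t$ changes each maximum in (A.18) by $\tilde O(1)$ whp. Since $\sigma^2n\lambda\alpha=n\delta\sigma^2g$, we have proved that
$$\operatorname{cov}(D_c,D_{c'})=n\delta\{\sigma^2g\,\mathcal R_\alpha(s)+\tilde O(n^{-1/36})\}. \tag{A.20}$$

Integrate (A.20) against $w(c)w(c')$. For each $c$, the relevant $c'$ form a set of length $\tilde O(n^{-1/3})$. Also $dc'=q\lambda\,ds$, and
$$n\sigma^2gq\lambda=4^{1/3}n^{2/3}\sigma^{8/3}F'^{1/3}g^{2/3}\le Cn^{2/3}.$$
The bound in Lemma 2 therefore gives, under (A.16) and for every measurable $\mathcal S\subset\mathcal C^\circ$,
$$\operatorname{var}\{M_{\mathcal S}(\theta)-M_{\mathcal S}(\theta')\}\le C|\mathcal S|\,n^{2/3}\delta. \tag{A.21}$$
For fixed $\vartheta\ne\vartheta'$, the limit in Lemma 2, dominated convergence and the relation $dc=F'\,du$ give
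$$\operatorname{var}\{\mathbb G_n(\vartheta)-\mathbb G_n(\vartheta')\}\to\Gamma(\vartheta-\vartheta'). \tag{A.22}$$

### A.6. Limit distribution of $\hat\beta$

Since $\mathbb G_n(0)=0$, (A.22) determines all limiting covariances. A fixed linear combination of values of $\mathbb G_n$ is a sum of centred 1-dependent variables. By (A.14), their third absolute moments add to $\tilde O(n^{-1/6})$. For a standardised 1-dependent sum, the Kolmogorov distance from normality is at most a constant times the sum of the third absolute moments [Chen and Shao (2004), Theorem 2.6]. The finite-dimensional distributions therefore converge to those of a centred Gaussian process $\mathbb G$ with the stated increments. It has a continuous version, because $\Gamma(\vartheta)\le C|\vartheta|$.

Fix an integer $k>2p$. Apply Rosenthal's inequality to the blocks of each parity, using (A.21) for the variances and (A.14) for the $k$th moments. Under (A.16),
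$$E|\mathbb G_n(\vartheta)-\mathbb G_n(\vartheta')|^k\le C|\vartheta-\vartheta'|^{k/2}.$$
For $1\le r\le L^{K_1}$, chain over lattices of mesh $2^{-j}r$ in the ball of radius $r$, stopping at the last mesh that exceeds $L^{-2K_3-1}$. The largest increment between neighbours at stage $j$ has expectation at most $Cr^{1/2}2^{-j(1/2-p/k)}$. By (A.15), the remainder after the last stage is uniformly $o(1)$ whp. It follows that $\mathbb G_n$ is asymptotically equicontinuous on compact sets, and that
$$E\sup_{|\vartheta|\le r}|\mathbb G_n(\vartheta)|\le Cr^{1/2}. \tag{A.23}$$
So the left-hand side of (A.13) converges weakly to $\mathbb M$, uniformly on compact sets.

Put $\hat\vartheta=n^{4/9}\hat\theta$. On the event where (A.12) and (A.13) hold, and for large $j$, the relation $2^j<|\hat\vartheta|\le2^{j+1}$ forces $\mathbb G_n(\hat\vartheta)\ge4^j/C$. By (A.23) this has probability at most $C2^{-3j/2}$. Summing over $j$ shows that $\hat\vartheta=O_P(1)$.

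The bound (A.23) passes to $\mathbb G$, so $\mathbb M(\vartheta)\to-\infty$ almost surely as $|\vartheta|\to\infty$. A continuous Gaussian process on $\mathbb R^p$ whose increments between distinct points have positive variance has almost surely at most one maximiser [Kim and Pollard (1990), Lemma 2.6]. Thus $\Theta$ exists and is unique. The argmax theorem [van der Vaart and Wellner (1996), Theorem 3.2.2] gives the first limit in (3.7). The second follows from the tightness of $\hat\vartheta$ and the convergence of suprema over compact sets.

On any line through the origin, $\mathbb G$ is a nonzero multiple of two-sided Brownian motion. Hence $\mathbb M$ almost surely takes positive values, so that $\mathbb M(\Theta)>0$ and $\Theta\ne0$. The formula for $p=1$ follows by Brownian scaling. This proves both theorems. $\square$

### A.7. Proofs of Lemmas 1 and 2

**Proof of Lemma 1.** Embed the vectors in independent Lévy processes $\mathbf S_k(t)$ with $\mathbf S_k(1)$ distributed as $\mathbf S_k$. Their generators are
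$$\mathcal A_k\Phi(x)=E\mathbf S_k\cdot\nabla\Phi(x)+\tfrac12\operatorname{tr}\{\operatorname{cov}(\mathbf S_k)\nabla^2\Phi(x)\}+\int\varrho_x(\phi_k)\,d\Lambda,$$
where $\varrho_x(y)$ is $\Phi(x+y)$ minus its second-order Taylor polynomial at $x$. For $\|y\|\le M_0$, the gradient of $\varrho_x$ has $\ell_1$ norm at most $\frac12M_0^2|\Phi|_3$. So $|(\mathcal A_1-\mathcal A_0)\Phi|$ is everywhere at most the stated bound. The derivative of $E\Phi\{\mathbf S_1(t)+\mathbf S_0(1-t)\}$ is an expectation of $(\mathcal A_1-\mathcal A_0)\Phi$. Integrate over $0\le t\le1$. $\square$

**Proof of Lemma 2.** We use three classical facts.

- Seen from its maximum, Brownian motion on a compact interval consists of two independent rescaled meanders. The meanders are independent of the location of the maximum, which has a density [Denisov (1984)].
- The law of the meander on $[0,1]$ has density $(\pi/2)^{1/2}/B(1)$ with respect to that of $B$ [Imhof (1984)]. This density is square integrable.
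- Almost surely $B(t)/|t|^{1/3}\to\infty$ as $|t|\to\infty$ [Dvoretzky and Erdős (1951)]. By time inversion, $B(t)/|t|\to\infty$ as $t\to0$.

*Step 1: Decomposition.* The process $W_\alpha-W_\alpha(0)$ is a Brownian motion, so $Ed_\alpha(s)=0$. Translating $x$ shows that $d_\alpha$ is stationary. Projecting the integrand of $W_\alpha$ onto functions of $x$ alone gives
$$W_\alpha(t)=\int W_0(t-\alpha\zeta)\,\nu(d\zeta)+R_\alpha(t).$$
Here $R_\alpha$ is stationary, Gaussian, independent of $W_0$ and $4\alpha$-dependent. Calculating its covariance shows that $\alpha^{-1/2}R_\alpha(\alpha\,\cdot)$ has the law of $R$.

Take $W=W_0$ in the definition of $\tau_s$, and put $V_s(t)=W_0(t)-(t-s)^2$ and
$$B_{s,\alpha}(t)=\alpha^{-1/2}\{V_s(\tau_s)-V_s(\tau_s+\alpha t)\},\qquad R_{s,\alpha}(t)=\alpha^{-1/2}R_\alpha(\tau_s+\alpha t).$$
Since $\nu$ has mean zero,
$$\alpha^{-1/2}d_\alpha(s)=\sup_t\Big\{R_{s,\alpha}(t)-\int B_{s,\alpha}(t-\zeta)\,\nu(d\zeta)\Big\}+\alpha^{3/2}\int\zeta^2\,d\nu. \tag{A.24}$$
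Given $W_0$, the process $R_{s,\alpha}$ has the law of $R$.

*Step 2: Moments.* We claim that $EB_{0,\alpha}(t)^4\le C$ for $|t|\le2$. For an integer $j$, let $\mathcal J=[j-2,j+3]$. For a path on $\mathcal J$ with maximiser $\tau$, let $\Psi$ be $\alpha^{-1/2}$ times its decrease from $\tau$ to $\tau+\alpha t$, and put $\Psi=0$ if $\tau+\alpha t\notin\mathcal J$.

For Brownian motion, the first two facts and the Cauchy–Schwarz inequality give $E\Psi^{16}\le C$. The increments of $V_0$ on $\mathcal J$ have a Cameron–Martin density with second moment at most $\exp\{C(1+j^2)\}$. So for $V_0$ we have $E\Psi^8\le\exp\{C(1+j^2)\}$. When $j\le\tau_0<j+1$, $B_{0,\alpha}(t)=\Psi$. By (A.19) and the Cauchy–Schwarz inequality,
$$EB_{0,\alpha}(t)^4\le\sum_j\exp\{C(1+j^2)-|j|^3/C\}\le C.$$

Taking $t=0$ in (A.24) now bounds the fourth moment of the negative part of $\alpha^{-1/2}d_\alpha(s)$. The substitution $x'=x+\alpha\zeta$ shows that $-d_\alpha$ has the law of $d_\alpha$ constructed from the reflection of $\nu$. The positive part is therefore bounded too, and
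$$E\{\alpha^{-1/2}d_\alpha(s)\}^4\le C. \tag{A.25}$$

*Step 3: Decay.* Let $|s|>8$. Restrict the suprema in $d_\alpha(0)$ to $|t|\le|s|/4$, and those in $d_\alpha(s)$ to $|t-s|\le|s|/4$. The restricted variables depend on disjoint parts of the white noise, so they are independent. By (A.19), they agree with the original variables outside an event of probability at most $p_s=C\exp(-|s|^3/C)$. Clipping the normalised variables at $\pm x$ and using (A.25) gives $|\mathcal R_\alpha(s)|\le C(x^{-1}+x^2p_s)$. The choice $x=p_s^{-1/3}$ proves the bound in the lemma. For $|s|\le8$ it follows from (A.25).

*Step 4: Local limits.* Let $\mathcal J$ be a compact interval and let $\tau$ maximise $V_s$ on $\mathcal J$. The increments of $W_0$ on $\mathcal J$ are equivalent to the pair consisting of $\tau$ and the path $V_s(\tau)-V_s(\tau+\cdot)$ on $\mathcal J-\tau$. By the first two facts and the Cameron–Martin theorem, the law of this pair is absolutely continuous with respect to a reference law. Under the reference law, $\tau$ is uniform and the path is the restriction of an independent copy of $B$.

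The process $\alpha^{-1/2}B(\alpha\,\cdot)$ has the law of $B$, and the germ sigma-field of $B$ at 0 is trivial. By the reverse martingale theorem, for every integrable variable $\chi$ and every bounded functional $\Psi$ of paths on $[-K,K]$,
$$E_{\rm ref}[\chi\,\Psi\{\alpha^{-1/2}B(\alpha\,\cdot)\}]\to E_{\rm ref}(\chi)\,E\Psi(B).$$
Consider an event that is determined by $W_0$ and on which $\tau_s$ is interior to $\mathcal J$. Take $\chi$ to be the Radon–Nikodym density times the conditional probability of this event, given the increments on $\mathcal J$. It follows that, conditionally on the event, $B_{s,\alpha}$ converges weakly to $B$ on compact sets.

For two disjoint intervals the increments are independent, and the same argument applies with the product of the reference laws. The event $\{\tau_0\ne\tau_s\}$ splits into countably many events, on each of which $\tau_0$ and $\tau_s$ are interior to fixed disjoint intervals. On this event, therefore, $B_{0,\alpha}$ and $B_{s,\alpha}$ converge jointly to independent copies of $B$. Given $W_0$, the restrictions of $R_{0,\alpha}$ and $R_{s,\alpha}$ to $[-K,K]$ are independent once $|\tau_0-\tau_s|>(2K+4)\alpha$.

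On $\{\tau_0=\tau_s\}$, by contrast, $R_{0,\alpha}=R_{s,\alpha}$ and $|B_{0,\alpha}(t)-B_{s,\alpha}(t)|=2\alpha^{1/2}|st|$.

*Step 5: Passage to the suprema.* We claim that
$$\lim_{K\to\infty}\limsup_{\alpha\to0}P\{B_{s,\alpha}(t)<|t|^{1/3}\text{ for some }|t|\ge K\}=0. \tag{A.26}$$
It suffices to work on the event that $\tau_s$ is interior to a fixed large interval $\mathcal J$. For those $t$ with $\tau_s+\alpha t\in\mathcal J$, the claim follows from the third fact, scaling and absolute continuity. For $\tau_s+x\notin\mathcal J$, uniqueness of the maximiser and the parabolic drift give $V_s(\tau_s)-V_s(\tau_s+x)\ge c_0|x|^{1/3}$ for a random $c_0>0$. For the remaining $t$ we thus have $B_{s,\alpha}(t)\ge c_0\alpha^{-1/6}|t|^{1/3}$, which proves (A.26).

Almost surely $R(t)=O(\log|t|)$ as $|t|\to\infty$. So (A.26) allows the supremum in (A.24) to be restricted to $|t|\le K$, outside an event whose probability tends to zero as $\alpha\to0$ and then $K\to\infty$. By Step 4, the pair $\alpha^{-1/2}(d_\alpha(0),d_\alpha(s))$ converges in law to a mixture. With probability $P(\tau_0=\tau_s)$ its components are the same copy of $\xi_\nu$, and otherwise they are independent copies.

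By (A.25), first and second moments converge. Hence $E\xi_\nu=0$ and $\mathcal R_\alpha(s)\to\omega(\nu)P(\tau_0=\tau_s)$.

*Step 6: The constants.* By (A.19), $\kappa<\infty$. The third fact and the absolute continuity in Step 4 show that $V_0(\tau_0)-V_0(\tau_0+x)\ge c_0|x|$ for all $x$, for a random $c_0>0$. Then $\tau_s=\tau_0$ whenever $|s|<c_0/2$, so $\kappa>0$.

Finally, $\xi_\nu\ge R(0)-\int B(-\zeta)\,\nu(d\zeta)$. If $\nu$ is not a point mass, then $R(0)$ is a nondegenerate normal variable independent of $B$. Thus $P(\xi_\nu>0)>0$ and $\omega(\nu)>0$. $\square$
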